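\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{Theorem}{section}
\numberwithin{equation}{section}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{A numerical form of Hartshorne's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}
We shall prove that a projective manifold of large dimension and small codimension, with equations of moderate degree, has the degree and all the Chern numbers of a complete intersection.

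Let $X\subset\p^N$ be a smooth irreducible complex variety of dimension $n$ and codimension $c$. Hartshorne's Conjecture \cite{Ha} predicts that $X$ is a complete intersection when $n\geq 2c+1$. This would force the Chern polynomial of the normal bundle $\N$ to factor as $\prod(1+d_ih)$, where $h$ is the hyperplane class and the $d_i$ are positive integers. Russo's Divisibility Theorem \cite[Theorem 2.8]{Ru} shows that, for manifolds with quadratic entry locus, small codimension has strong arithmetic consequences. These rule out certain potential counterexamples to the conjecture, see \cite[Remark 3.3]{Ru}. Nash \cite{Na} traced that theorem to topological $K$-theory. Here we obtain arithmetic restrictions without any assumption on entry loci or on rational curves.

The conjecture was proved for manifolds defined by quadrics by Ionescu and Russo \cite{IR}. For equations of degree at most $d$, Bertram, Ein and Lazarsfeld \cite{BEL} reach its conclusion when $N\geq 2cd$. It also holds when $\deg(X)$ is small with respect to $n$; see \cite{Ha,ESS,Pa}. The strongest result of this kind is due to Fedorov \cite{Fe}, who treats $\deg(X)\leq n-1$ and whose key step is the above factorization, obtained by Mori theory. In all these cases $X$ is a Fano manifold. In the range of the conjecture, however, most complete intersections of quartics with $n$ close to $2c$ are already of general type. As far as we know, for a given $d\geq 4$ not even the numerical consequences of the conjecture were known throughout that range in large dimension.

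Our main result is Theorem \ref{main}. \emph{Let $0<\eps<1$, let $n$ be large in terms of $\eps$, and suppose that $c\leq(1-\eps)n$ and that $X$ is defined by equations of degree at most $n^{\eps/5}$. Then there are positive integers $d_1,\dots,d_c$ such that $X$ has the degree, the Hilbert polynomial and all the Chern numbers of a complete intersection of type $(d_1,\dots,d_c)$.} It is enough that the equations define $X$ near one point. The choice $\eps=1/2$ covers the whole range of the conjecture, and the theorem says that numerically the ratio $2$ between dimension and codimension can be lowered to any ratio greater than $1$. No further lowering is possible, by Example \ref{segre}. For each $d$, the numerical form of the conjecture therefore holds for manifolds defined in degree $d$, with at most finitely many families of exceptions, Corollary \ref{finite}. For $n\geq 4c$ we give an explicit version in which $d$ may grow linearly with $n$, Theorem \ref{linear}.

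We do not prove that these manifolds are complete intersections, except under the additional hypotheses of Section \ref{applications}; see Remark \ref{open}.

The proof has three steps. The equations bound the power sums of the Chern roots of $\N$, Section \ref{bounds}. In degree at most $(n-c)/2$ these power sums satisfy Schwarzenberger's integrality conditions, by the Barth--Larsen Theorem. An interpolation argument, modelled on P\'olya's theorem on integer valued entire functions \cite{Po}, then shows that they are those of a virtual sum of line bundles. Beyond that degree the cohomology of $X$ is unknown. There Adams' integrality theorem \cite{Ad} makes any discrepancy divisible by a number of factorial size, while the equations keep it of exponential size, so that it vanishes. Schwarzenberger's conditions have long been used in codimension two, for instance in \cite{HS}.

In Section \ref{applications} we deduce that $X$ is a complete intersection if $\N$ is semistable, or if $X$ is cut out by at most $N-1$ equations of the same degree. We also show that, in the range of the conjecture, a non-degenerate $X$ has degree at least $2^c$ and the quadrics containing it cut out a complete intersection.

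\section{Definitions, topological preliminaries and an example}\label{prel}
The ground field is $\mathbb C$, and $X\subset\p^N$ is always smooth and irreducible, of dimension $n$ and codimension $c\geq1$. We put
\[E=\N(-1).\]
This bundle of rank $c$ is generated by the sections coming from $\mathbb C^{N+1}$. The section attached to a point $p\in\p^N$ vanishes at $x\in X$ exactly when $p$ lies on the embedded tangent space $T_xX$.

For an irreducible subvariety $W\subseteq X$ and a class $\alpha\in H^{2j}(X,\Q)$ with $j\leq\dim(W)$, we write
\[\langle\alpha\rangle_W=\frac1{\deg(W)}\int_W\alpha\, h^{\dim(W)-j},\qquad \langle\alpha\rangle=\langle\alpha\rangle_X.\]
If $P$ is a homogeneous symmetric polynomial in $c$ variables, then $P(E)$ denotes its value on the Chern roots of $E$. In particular $c_j$, $s_j$ and $p_j=j!\,\ch_j(E)$ denote the integral classes given by the elementary, the complete and the power sum symmetric polynomials.

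\begin{Definition}
We say that $X$ is a \emph{numerical complete intersection of type $(d_1,\dots,d_c)$} if the $d_i$ are positive integers, $\deg(X)=d_1\cdots d_c$, and
\[\langle P(\N)\rangle=P(d_1,\dots,d_c)\]
for every homogeneous symmetric polynomial $P$ of degree at most $n$.
\end{Definition}

Since $c(T_X)=(1+h)^{N+1}/c(\N)$, all intersection numbers of $h$ and of the Chern classes of $X$ then agree with those of a smooth complete intersection of that type. By Riemann--Roch, so do the Hilbert polynomial and all the numbers $\chi(\Omega_X^i(t))$.

\begin{Definition}
For an integer $d\geq1$, let $U_d\subseteq X$ be the set of points at which some $c$ forms of degree $d$ vanishing on $X$ have independent differentials. We say that $X$ is \emph{generically defined in degree $d$} if $U_d\neq\emptyset$.
\end{Definition}

In this case $X$ is a component of the zero locus of $c$ forms of degree $d$, so that $\deg(X)\leq d^c$ by the refined B\'ezout Theorem \cite[Example 12.3.1]{Fu}. If $X$ is cut out scheme theoretically by forms of degree at most $d$, then $U_d=X$.

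\begin{Example}\label{segre}
The Segre variety $\p^1\times\p^{n-1}\subset\p^{2n-1}$ is cut out by quadrics and has $c=n-1$. Its curve section is rational of degree $n$, whence $\langle c_1\rangle=2-2/n$. For $n\geq3$ it is not a numerical complete intersection.
\end{Example}

From now on we suppose $n\geq c+2$ and we set
\[b=\left\lfloor\frac{n-c}2\right\rfloor.\]
We need two theorems from topology.

\begin{Theorem}[Barth--Larsen, \cite{La}]\label{BL}
We have $\pi_i(\p^N,X)=0$ for $i\leq n-c+1$. In particular $X$ is simply connected, and $H^i(\p^N,\Z)\to H^i(X,\Z)$ is an isomorphism for $i\leq n-c$.
\end{Theorem}

\begin{Theorem}[Adams, \cite{Ad}]\label{Adams}
Let $M(r)=\prod_\ell \ell^{\lfloor r/(\ell-1)\rfloor}$, the product being taken over all primes. If $Y$ is a $(2b-1)$-connected finite complex and $\xi\in\widetilde K(Y)$, then $M(r)\ch_{b+r}(\xi)$ is the image of an integral class for every $r\geq0$.
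\end{Theorem}

Here and below $K$ is topological $K$-theory. Mertens' estimate $\sum_{\ell\leq x}\frac{\log\ell}{\ell-1}=\log x+O(1)$ gives $\log M(r)\leq r\log(r+1)+O(r)$. As $j!\geq(j/e)^j$, there is an absolute constant $C_0$ such that
\begin{equation}\label{gain}
\frac{M(j-b)}{j!}\leq C_0^n\,b^{-b}\qquad\text{for } b<j\leq n.
\end{equation}

Let $\Lambda$ be the linear form on the polynomials of degree at most $b$ in $\Q[y]$ defined by $\Lambda(y^j)=\langle p_j\rangle$. Thus $\Lambda(1)=c$.

\begin{Proposition}\label{top}
The following hold.
\begin{enumerate}
\item For $j\leq b$ we have $p_j=\Lambda(y^j)h^j$. If $\deg(f)\leq b$ and $f(\Z)\subseteq\Z$, then $\Lambda(f)\in\Z$.
\item If $\xi\in K(X)$ and $\ch_j(\xi)=0$ for $0\leq j\leq b$, then $M(j-b)\ch_j(\xi)$ is the image of an integral class for every $j>b$.
\end{enumerate}
\end{Proposition}
\begin{proof}
By Theorem \ref{BL}, a linear inclusion $\p^b\subset\p^N$ is homotopic to a continuous map $g:\p^b\to X$. This map pulls $\O(1)$ back to $\O(1)$, and it is an isomorphism on homology and cohomology in degrees at most $2b$. This gives the first assertion of (1).

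The group $K(\p^b)$ is generated by the classes of the $\O(k)$, and the Chern character is injective on it. Write $g^*E=\sum u_k[\O(k)]$ with $u_k\in\Z$. Then $\Lambda(f)=\sum u_kf(k)$ whenever $\deg(f)\leq b$, which completes the proof of (1).

In (2) we have $g^*\xi=0$, so that $\xi$ comes from the reduced $K$-group of the mapping cone of $g$. The cone is simply connected and has no reduced homology in degrees at most $2b$. Hence Theorem \ref{Adams} applies to it.
\end{proof}

\section{Bounds for the Chern numbers of the normal bundle}\label{bounds}
We compare $E$ with $\O(d)^{\oplus c}$. It is essential for what follows that the bounds involve binomial coefficients and not powers of $c$.

\begin{Lemma}\label{bezout}
Let $W\subseteq X$ be an irreducible subvariety meeting $U_d$. Let $1\leq i_1,\dots,i_u\leq c$ and $j_1,\dots,j_v\geq1$ have total sum at most $\dim(W)$. Then
\[0\leq\langle c_{i_1}\cdots c_{i_u}s_{j_1}\cdots s_{j_v}\rangle_W\leq\prod_{a=1}^u\binom c{i_a}d^{i_a}\prod_{a=1}^v\binom{c-1+j_a}{j_a}d^{j_a}.\]
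\end{Lemma}
\begin{proof}
We use the following standard fact. Let $G$ be a globally generated bundle of rank $\dim(T)$ on an irreducible projective variety $T$, and let $T^\circ$ be a smooth dense open subset. A general section of $G$ has exactly $\int_Tc_{\rm top}(G)$ zeros, all in $T^\circ$. An arbitrary section has at most this number of isolated zeros in $T^\circ$, because such zeros survive a small perturbation.

Choose $c$ forms of degree $d$ vanishing on $X$ whose differentials are independent at some point of $W$. Multiplying the differentials by a general linear form, we get a map
\[\phi:E_{|W}\to\O_W(d)^{\oplus c}\]
which is an isomorphism over a smooth dense open subset $W^\circ$.

Let $T$ be the fibre product over $W$ of the varieties $W\times\p^{c-i_a}$, $a=1,\dots,u$, and of $v$ copies of the bundle $\p(E_{|W})$ of one dimensional quotients. Let $G$ be the direct sum on $T$ of the following bundles:
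\begin{itemize}
\item[--] $E\boxtimes\O(1)$, for each factor $W\times\p^{c-i_a}$;
\item[--] $\O_{\p(E)}(1)^{\oplus(c-1+j_a)}$, for the $a$-th copy of $\p(E_{|W})$;
\item[--] $\O_W(1)^{\oplus k}$, where $k=\dim(W)-\sum i_a-\sum j_a$.
\end{itemize}
Then $G$ is globally generated of rank $\dim(T)$. Pushing forward to $W$, we find
\[\int_Tc_{\rm top}(G)=\deg(W)\,\langle c_{i_1}\cdots c_{i_u}s_{j_1}\cdots s_{j_v}\rangle_W.\]
In particular this number is not negative.

Construct $T'$ and $G'$ in the same way from $\O_W(d)^{\oplus c}$ instead of $E_{|W}$. The top Chern number of $G'$ is $\deg(W)$ times the upper bound in the statement. A section of $G$ is a list of sections of $E_{|W}$ and of $\O_W(1)$. Applying $\phi$ to the former, we obtain a section of $G'$. Over $W^\circ$ the map $\phi$ identifies $T$ with $T'$, and the zeros of the two sections correspond. So the zeros of a general section of $G$ are isolated zeros of a section of $G'$, and the upper bound follows.
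\end{proof}

\begin{Proposition}\label{power}
Let $W\subseteq X$ be an irreducible subvariety meeting $U_d$, and set
\[R=\left\lceil\frac{100\,d\,(c+b)}b\right\rceil.\]
If $j_1,\dots,j_r\geq1$ have sum at most $\dim(W)$, then
\[|\langle p_{j_1}\cdots p_{j_r}\rangle_W|\leq2^{rb/10}R^{j_1+\dots+j_r}.\]
\end{Proposition}
\begin{proof}
Logarithmic differentiation of $\sum s_jt^j=(\sum(-1)^ic_it^i)^{-1}$ gives
\[p_j=\sum_{i=0}^{j-1}(-1)^i(j-i)\,c_is_{j-i}.\]
By Lemma \ref{bezout}, the number to be estimated is at most $B_{j_1}\cdots B_{j_r}$, where $B_j$ is $jd^j$ times the coefficient of $t^j$ in $\left(\frac{1+t}{1-t}\right)^c$. This series has non-negative coefficients. Evaluate it at $\rho=b/(50(c+b))$. Since $\frac{1+\rho}{1-\rho}\leq e^{3\rho}$, we get
\[B_j\leq j\,(d/\rho)^je^{3c\rho}\leq(2d/\rho)^je^{3b/50}\leq2^{b/10}R^j.\qedhere\]
\end{proof}

\section{Integrality of the Chern roots}\label{roots}
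The first lemma is purely arithmetic. As in \cite{Po}, it rests on the smallness of a binomial polynomial near the middle of its string of zeros.

\begin{Lemma}\label{polya}
Let $R\geq1$ and $b\geq100R$ be integers. Let $\Lambda$ be a linear form on the polynomials of degree at most $b$ in $\Q[y]$. Suppose that $\Lambda(f)\in\Z$ whenever $f(\Z)\subseteq\Z$, and that $|\Lambda(y^j)|\leq2^{b/10}R^j$ for $0\leq j\leq b$. Then there are integers $a_k$ with $|a_k|\leq2^b$ such that
\[\Lambda(f)=\sum_{|k|\leq2R}a_kf(k)\qquad\text{whenever }\deg(f)\leq b.\]
\end{Lemma}
\begin{proof}
Put $\|\sum\gamma_jy^j\|=\sum|\gamma_j|R^j$. This norm is submultiplicative, and $|\Lambda(f)|\leq2^{b/10}\|f\|$. Expanding $(1+1/10)^{a+j}$ shows that
\begin{equation}\label{binom}
\binom{a+j}j\leq11^a\,(1.1)^j.
\end{equation}
Note also that $11^{2R}\leq2^{7R}\leq2^{0.07b}$.

List the integers as $k_0,k_1,k_2,\ldots=0,1,-1,2,-2,\dots$ and set
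\[f_j(y)=\frac1{j!}\prod_{i<j}(y-k_i).\]
The zeros of $f_j$ are $j$ consecutive integers, so that $f_j(\Z)\subseteq\Z$. From $|k_i|\leq(i+1)/2$ and \eqref{binom} we obtain
\[\|f_j\|\leq\prod_{i=1}^j\frac{R+i/2}i=2^{-j}\binom{2R+j}j\leq2^{0.07b}(0.55)^j.\]
Let $m=\lfloor b/4\rfloor$. If $2m+1\leq j\leq b$, then $j\geq(b-1)/2$, and
\[|\Lambda(f_j)|\leq2^{0.17b-0.43(b-1)}<1.\]
Being an integer, $\Lambda(f_j)$ is zero. These $f_j$ span the polynomials of degree at most $b$ which vanish at $-m,\dots,m$. Therefore
\[\Lambda(f)=\sum_{|k|\leq m}a_kf(k),\qquad a_k=\Lambda(L_k),\]
where $L_k$ is the Lagrange polynomial of degree $2m$ which is $1$ at $k$ and $0$ at the other nodes. It takes integer values at $2m+1$ consecutive integers, hence at all integers. Thus $a_k\in\Z$.

We have
\[\|L_k\|\leq\frac{\prod_{|i|\leq m,\ i\neq k}(R+|i|)}{(m+k)!\,(m-k)!}\leq\binom{R+m}m^2\leq2^{0.07b}(1.1)^{2m},\]
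which gives $|a_k|\leq2^b$. Finally, $y^{2m}L_k$ has degree $4m\leq b$, and $b\leq5m$. Hence
\[|a_k|\,k^{2m}=|\Lambda(y^{2m}L_k)|\leq2^{0.17b}(1.1R)^{2m}\leq(2R)^{2m}.\]
So the integer $a_k$ vanishes for $|k|>2R$.
\end{proof}

The integers $a_k$ may a priori be negative. The next lemma uses the rank of $E$ to exclude this. Since $c\leq n$, we can define $x_1,\dots,x_c\in\mathbb C$ by
\begin{equation}\label{xi}
\sum_{i=0}^c\langle c_i\rangle t^i=\prod_{i=1}^c(1+x_it).
\end{equation}

\begin{Lemma}\label{rank}
Suppose that $\sum_ix_i^j=\sum_{|k|\leq2R}a_kk^j$ for $0\leq j\leq c+4R$. Then the $x_i$ are non-negative integers, and the equality holds for every $j\geq0$.
\end{Lemma}
\begin{proof}
The two sides are the moments of two signed measures, supported together on at most $c+4R+1$ points. By the Vandermonde determinant the measures coincide. So all their moments agree and the $x_i$ are integers. The polynomial \eqref{xi} has non-negative coefficients, because $E$ is globally generated. It therefore has no positive root, and no $x_i$ is negative.
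\end{proof}

The last observation also appears in the proof of \cite[Proposition 2.1]{Fe}. When the Barth--Larsen range is long enough, we can already conclude.

\begin{Theorem}\label{linear}
Let $X\subset\p^N$ be generically defined in degree $d$, with $n\geq4c$ and $n\geq10^5d$. Then there are positive integers $d_1,\dots,d_c$ such that
\[c(\N)=\prod_{i=1}^c(1+d_ih)\quad\text{in }H^*(X,\Z),\qquad\deg(X)=d_1\cdots d_c.\]
\end{Theorem}
\begin{proof}
Here $b\geq3n/8-1/2\geq c$, so that the number $R$ of Proposition \ref{power} is at most $200d\leq n/500$. It follows that $b\geq100R$, that $b\geq c+4R$ and that $\Lambda(1)=c\leq2^{b/10}$. By Propositions \ref{top} and \ref{power}, Lemma \ref{polya} applies to $\Lambda$.

By Theorem \ref{BL} we have $c_i=\langle c_i\rangle h^i$ in integral cohomology for all $i\leq c$. Hence $\Lambda(y^j)=\sum x_i^j$ for $j\leq b$, and Lemma \ref{rank} shows that the $x_i$ are non-negative integers. Put $d_i=x_i+1$. The degree is given by the self-intersection formula $c_c(\N)=\deg(X)h^c$.
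\end{proof}

In the range of Hartshorne's Conjecture, Theorem \ref{BL} may control only half of the Chern classes of $\N$, and for $c$ close to $n$ it controls only a small fraction of them. Part (2) of Proposition \ref{top} takes care of the others.

\begin{Theorem}\label{main}
For every $0<\eps<1$ there is an integer $n_0(\eps)$ with the following property. Let $X\subset\p^N$ be smooth, irreducible and generically defined in degree $d$, with
\[n\geq n_0(\eps),\qquad c\leq(1-\eps)n,\qquad d\leq n^{\eps/5}.\]
Then $X$ is a numerical complete intersection, say of type $(d_1,\dots,d_c)$. Moreover, if $W\subseteq X$ is an irreducible subvariety which meets $U_d$ and has degree at most $d^n$, then
\[\langle P(\N)\rangle_W=P(d_1,\dots,d_c)\]
for every homogeneous symmetric polynomial $P$ of degree at most $\dim(W)$.
\end{Theorem}
\begin{proof}
Throughout, $n$ is large in terms of $\eps$. We have $(\eps n-1)/2\leq b\leq n/2$ and $c+b\leq n$. Hence $R\leq400d/\eps$, $b\geq100R$ and $c\leq2^{b/10}$. By Propositions \ref{top} and \ref{power}, Lemma \ref{polya} applies to $\Lambda$. With the integers $a_k$ it provides, set
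\[v_j=\sum_{|k|\leq2R}a_kk^j,\qquad\xi=[E]-\sum_{|k|\leq2R}a_k[\O_X(k)]\in K(X).\]
Then $j!\ch_j(\xi)=p_j-v_jh^j$ for all $j$, and this class is zero for $j\leq b$. Furthermore
\begin{equation}\label{vj}
|v_j|\leq(4R+1)2^b(2R)^j\leq4^b(2R)^j.
\end{equation}

Let $W$ be as in the statement; note that $W=X$ is allowed, since $\deg(X)\leq d^c$. We claim that
\begin{equation}\label{claim}
\langle p_j\,\mu\rangle_W=v_j\langle\mu\rangle_W
\end{equation}
for every $j\geq1$ and every product $\mu=p_{j_1}\cdots p_{j_r}$, $r\geq0$, with $j+j_1+\dots+j_r\leq\dim(W)$.

This is clear for $j\leq b$, so let $j>b$. A factor of $\mu$ with index at most $b$ is a scalar multiple of a power of $h$, and can be removed from both sides. Thus we may assume that all $j_a>b$, which forces $(r+1)b\leq n$. Proposition \ref{power} and \eqref{vj} now give
\[|\langle p_j\mu\rangle_W-v_j\langle\mu\rangle_W|\leq2^{n/10}R^n+4^b\,2^n\,2^{n/10}R^n\leq(10R)^n.\]
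On the other hand, by part (2) of Proposition \ref{top},
\[I=\deg(W)\,\frac{M(j-b)}{j!}\,\bigl(\langle p_j\mu\rangle_W-v_j\langle\mu\rangle_W\bigr)\]
is the value of an integral class on $W$, hence an integer. By \eqref{gain},
\[|I|\leq d^n(10C_0R)^nb^{-b}\leq(4000C_0/\eps)^n\,d^{2n}\,b^{-b}.\]
The logarithm of the right hand side is at most
\[\frac{2\eps}5\,n\log n-\frac\eps2\,n\log n+O_\eps(n),\]
which is negative. So $I=0$ and \eqref{claim} is proved.

By induction on the number of factors, $\langle p_{j_1}\cdots p_{j_r}\rangle_W=v_{j_1}\cdots v_{j_r}$ whenever $\sum j_a\leq\dim(W)$. The power sums generate the symmetric polynomials over $\Q$. Taking $W=X$, we see that $P\mapsto\langle P(E)\rangle$ is multiplicative in total degree at most $n$. Hence $\langle P(E)\rangle=P(x_1,\dots,x_c)$ in these degrees, with the $x_i$ of \eqref{xi}. In particular $\sum x_i^j=v_j$ for $0\leq j\leq n$.

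Since $c+4R\leq n$, Lemma \ref{rank} shows that the $x_i$ are non-negative integers. Put $d_i=x_i+1$. For every $W$ as above we have $\langle P(E)\rangle_W=P(x_1,\dots,x_c)$, since this holds for products of power sums. Twisting by $\O(1)$ gives the formula for $\N$. Finally $\deg(X)=\langle c_c(\N)\rangle=d_1\cdots d_c$, by the self-intersection formula.
\end{proof}

\begin{Corollary}\label{finite}
Fix $d\geq1$ and $0<\eps<1$. The manifolds generically defined in degree $d$, with $c\leq(1-\eps)n$, which are not numerical complete intersections belong to finitely many families. This applies in particular to those with $n\geq2c+1$.
\end{Corollary}
\begin{proof}
Theorem \ref{main} bounds $n$. This bounds $N\leq2n$ and $\deg(X)\leq d^c$.
\end{proof}

\section{Some geometric applications}\label{applications}
In this section $X$ satisfies the hypotheses of Theorem \ref{main}, and $(d_1,\dots,d_c)$ is its type. We first locate the $d_i$.

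\begin{Corollary}\label{degree}
The following hold.
\begin{enumerate}
\item If $X$ is cut out scheme theoretically by forms of degree at most $d$, then $d_i\leq d$ for all $i$. In particular no prime greater than $d$ divides $\deg(X)$.
\item If $X$ is non-degenerate and $n\geq2c+1$, then $d_i\geq2$ for all $i$. In particular $\deg(X)\geq2^c$.
\end{enumerate}
\end{Corollary}
\begin{proof}
In case (1) the bundle $\N^*(d)$ is globally generated. So $\prod(1+(d-d_i)t)$ has non-negative coefficients and no positive root.

If some $d_i=1$, then $\langle c_c(E)\rangle=0$, so that a general point of $\p^N$ lies on no tangent space to $X$. Since $N<2n$, the tangent and secant varieties of $X$ coincide by the Fulton--Hansen Theorem. Thus the secant variety is not $\p^N$. For a non-degenerate $X$, Zak's Theorem on Linear Normality then gives $N\geq\frac32n+2$; see \cite[Chapters I and II]{Za}. This contradicts $n\geq2c+1$ and proves (2).
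\end{proof}

\begin{Corollary}\label{stable}
If $\N$ is slope semistable with respect to $h$, then $X$ is a complete intersection of hypersurfaces of the same degree. In particular $\N$ is never stable if $c\geq2$.
\end{Corollary}
\begin{proof}
Bogomolov's inequality reads
\[0\leq\langle2c\cdot c_2(\N)-(c-1)c_1(\N)^2\rangle=-\sum_{i<j}(d_i-d_j)^2.\]
So all the $d_i$ are equal to some integer $e$. The bundle $\N(-e)$ is semistable, and its $\ch_1$ and $\ch_2$ have degree zero. By \cite[Theorem 2]{Si} it is an iterated extension of stable bundles with vanishing Chern classes, and these are flat by \cite{UY}. As $X$ is simply connected, they are trivial and $H^1(\O_X)=0$. Hence $\N\simeq\O_X(e)^{\oplus c}$. By a theorem of Faltings, a manifold with $n\geq c$ whose normal bundle is a sum of bundles $\O_X(e_i)$ is a complete intersection; see \cite{Fa1,Fa2}.
\end{proof}

Faltings also proved that a manifold cut out by at most $N/2$ equations is a complete intersection, and Netsvetaev \cite{Ne} refined this bound. For equations of one degree we can allow almost $N$ of them.

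\begin{Corollary}\label{few}
If $X$ is cut out scheme theoretically by $m\leq N-1$ forms of degree $d$, then it is a complete intersection of type $(d,\dots,d)$.
\end{Corollary}
\begin{proof}
The equations give an exact sequence of bundles
\[0\to\N(-d)\to\O_X^{\oplus m}\to Q\to0,\]
with $Q$ of rank $m-c<n$. So $\langle c_n(Q)\rangle=0$. This number is the complete symmetric polynomial of degree $n$ in the integers $d-d_i$, which are non-negative by Corollary \ref{degree}. Hence all $d_i=d$ and $\deg(X)=d^c$.

Choose $c$ of the forms with independent differentials at a general point of $X$. By the refined B\'ezout Theorem their zero scheme has no component other than $X$. It is thus a generically reduced complete intersection, so it is reduced and equal to $X$.
\end{proof}

Our last application uses the statement of Theorem \ref{main} about subvarieties, in a dimension where the Barth--Larsen Theorem gives no information.

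\begin{Corollary}\label{quadrics}
Suppose that $X$ is non-degenerate, that it is cut out scheme theoretically by forms of degree at most $d$, and that $n\geq2c+1$. Then every quadric containing $X$ is smooth along $X$, and a basis of the quadratic forms vanishing on $X$ is a regular sequence.
\end{Corollary}
\begin{proof}
Let $q\neq0$ be a quadratic form vanishing on $X$, and suppose that its vertex meets $X$. The intersection is the zero locus of the section $dq$ of $\N^*(2)$, and it is a linear section of $X$. So any component $W$ of it satisfies $\dim(W)\geq n-c>c$ and $\deg(W)\leq\deg(X)\leq d^n$. By Theorem \ref{main} and Corollary \ref{degree},
\[\langle c_c(E)\rangle_W=\prod(d_i-1)>0.\]
Every section of $E$ therefore vanishes somewhere on $W$, that is, the spaces $T_wX$ with $w\in W$ cover $\p^N$. But the quadric is a cone with vertex $w$ containing $X$, so it contains $T_wX$. This contradicts $q\neq0$.

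A basis $q_1,\dots,q_r$ of the quadratic forms vanishing on $X$ thus has independent differentials at every point of $X$. So $r\leq c$, and the zero scheme of the $q_i$ is smooth of codimension $r$ along $X$. Each of its components has dimension at least $N-r\geq n>c$. It therefore meets $X$ and has codimension $r$.
\end{proof}

\begin{Remark}\label{open}
By the theorem of Faltings used in Corollary \ref{stable}, Hartshorne's Conjecture for $n\geq n_0(1/2)$ and equations of degree at most $n^{1/10}$ is reduced to showing that $\N$ is isomorphic to the bundle $\bigoplus\O_X(d_i)$, whose Chern numbers it shares. We have not been able to prove this in general.
\end{Remark}

\end{document}
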